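\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corollary}[prop]{Corollary}
\newtheorem{remark}[prop]{Remark}
\newtheorem{definition}[prop]{Definition}
\newtheorem{conjecture}[prop]{Conjecture}
\newtheorem{problem}[prop]{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Sc}{\mathrm{Sc}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\AVR}{\mathrm{AVR}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}

\title{Geometry of Pinched Ricci Curvature on Non-collapsed Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C21; Secondary 53C23}
\keywords{Ricci pinching, Euclidean volume growth, Integral of scalar curvature, Ricci limit space, ALE manifold}

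\begin{document}

\begin{abstract}
We study the Hamilton--Ni pinching problem for manifolds with Euclidean volume growth. In every dimension, and with no upper curvature bound, we prove that non-collapsed limits of Ricci-pinched manifolds are regular away from codimension four. It follows that the asymptotic cones are Ricci flat and that a large volume ratio forces flatness. In dimension four the sharp threshold is $1/2$. We then show that Euclidean volume growth alone does not force Ricci flatness, by constructing an ALE four-manifold with positive, pinched Ricci curvature. The same manifold carries a metric with $\Ric\geq0$ which is flat outside a compact set and is not Ricci flat.
\end{abstract}

\maketitle

\section{Introduction}

Myers' theorem bounds the size of a manifold by a positive lower bound on its Ricci curvature. One may ask what is left of it when this bound is replaced by a scale-invariant condition. In dimension three the answer, conjectured by Hamilton, is due to Chen--Zhu, Lott, Deruelle--Schulze--Simon and Lee--Topping.

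\begin{theorem}[Pinching Theorem, \cite{CZ,Lott,DSS1,LT}]
A complete three-manifold with $\Ric\geq\eps\,\Sc\, g\geq0$ for some $\eps>0$ is compact or flat.
\end{theorem}

In higher dimensions one has to allow for Ricci-flat manifolds, and Ni formulated the following question.

\begin{conjecture}[Hamilton--Ni, see \cite{Ni,DJ}]\label{conj}
A complete manifold $(M^n,g)$, $n\geq3$, with
\begin{equation}\label{pinch}
\Ric\geq\eps\,\Sc\,g\geq0\quad\text{for some }\eps>0
\end{equation}
is compact or Ricci flat.
\end{conjecture}

Under the stronger PIC1 pinching condition, this was proved by Deruelle--Schulze--Simon \cite{DSS2} for Euclidean volume growth, and in general by Deruelle--Lee--Schulze--Simon--Topping \cite{DLSST}. For K\"ahler manifolds, it was proved by Liu--Ni \cite{LN} for Euclidean volume growth and quadratic curvature decay, and in general by Deng--Ji \cite{DJ}. These arguments need either a curvature condition preserved by the Ricci flow or a complex structure. Here we assume neither, and consider the non-collapsed case. Write $\AVR(M)=\lim_{r\to\infty}\vol B(p,r)/(\omega_nr^n)$ for the asymptotic volume ratio.

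\begin{problem}\label{problem}
Let $(M^n,g)$ be complete, satisfy \eqref{pinch}, and have $\AVR(M)>0$. Is $M$ Ricci flat?
\end{problem}

We show that the answer is yes for the asymptotic cones of $M$, yes when $\AVR(M)$ is large, and no in general.

Part of our argument has a parallel in B. Zhu's work \cite{Zhu} on positive scalar curvature and volume growth. Zhu passes to a non-collapsed Ricci limit with many Euclidean factors, and excludes the few remaining models by an obstruction on the smooth manifolds, so that no curvature has to be defined on the limit. He also controls integrals of scalar curvature through the radial Ricci curvature and a Bochner formula. Split limits and the Bochner formula also appear in our proofs. The obstruction in \cite{Zhu} is the torical band inequality, and ours comes from the Bianchi identity. It allows an additive constant in \eqref{pinch}.

\begin{definition}
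Let $n\geq3$, $0<\eps\leq\frac1{2n}$ and $K\geq0$. A metric is $(\eps,K)$-pinched if
$\Ric\geq(\eps\,\Sc-K)g$. We set
$$\alpha_0=\frac{2(n-2)\eps}{1-2\eps}\in(2\eps,1).$$
\end{definition}

After decreasing $\eps$, condition \eqref{pinch} is the case $K=0$. Every metric with bounded Ricci curvature is also $(\eps,K)$-pinched for some $K$. Pinching gives no pointwise upper bound on any curvature, but it does give the following integral bound. We write $g_E$ for the Euclidean metric.

\begin{prop}\label{improve}
Let $g$ be a smooth $(\eps,1)$-pinched metric on $B_1\subset\R^n$ for which the coordinates are harmonic. Suppose that $\frac12g_E\leq g\leq2g_E$ and $[g]_{C^\alpha}\leq1$, where $0<2\alpha<\alpha_0$. Then, with $C=C(n,\eps,\alpha)$,
$$\int_{B_r(x)}|\Ric|\leq Cr^{n-2+2\alpha}\quad(x\in B_{1/2},\ r\leq\tfrac14),\qquad [g]_{C^{2\alpha}(B_{1/2})}\leq C.$$
\end{prop}

With this estimate, the codimension four theorem of Cheeger--Naber \cite{CN} extends from bounded to pinched Ricci curvature.

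\begin{theorem}\label{codim}
Let $(M_i^n,g_i,p_i)$ be complete $(\eps,K)$-pinched manifolds with $\vol B(p_i,1)\geq v>0$, converging in the pointed Gromov--Hausdorff sense to $X$. Then the singular set of $X$ is closed and has Hausdorff dimension at most $n-4$. Its complement is a manifold with a Riemannian metric which is locally $C^\alpha$ for every $\alpha<\alpha_0$.
\end{theorem}

For $n\geq4$, let $v_n$ be the supremum of $\vol(Z)/\vol(\Sp^m)$ over all closed connected manifolds $Z^m$, $3\leq m\leq n-1$, with $\Ric_Z=(m-1)g_Z$, other than the unit spheres. Anderson \cite{An} proved that $v_n<1$, and clearly $v_4=\frac12$.

\begin{theorem}\label{gap}
Let $(M^n,g)$, $n\geq4$, be complete, satisfy \eqref{pinch}, and have $\AVR(M)>0$. Then
\begin{itemize}
\item every asymptotic cone of $M$ is smooth and Ricci flat away from a closed set of dimension at most $n-4$;
\item if $\AVR(M)>v_n$, then $M$ is isometric to $\R^n$.
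\end{itemize}
\end{theorem}

The threshold does not depend on $\eps$. In dimension four the Eguchi--Hanson metric shows that it is sharp, and we can also describe the end.

\begin{corollary}\label{four}
Let $(M^4,g)$ be as in Theorem \ref{gap}. Every asymptotic cone of $M$ is a flat cone $\R^4/\Gamma$, with $\Gamma$ acting freely on $\Sp^3$, and the complement of a compact subset of $M$ is diffeomorphic to $\R\times\Sp^3/\Gamma$. If $\AVR(M)>\frac12$, or if $M$ is simply connected at infinity, then $M$ is isometric to $\R^4$.
\end{corollary}

Finally, Ricci flatness need not pass from the cone to the manifold.

\begin{theorem}\label{example}
There are a finite group $\Gamma\subset SO(4)$ acting freely on $\Sp^3$ and a smooth four-manifold $M$, whose only end is that of $\R^4/\Gamma$, carrying complete metrics $g_1,g_2$ such that
\begin{itemize}
\item $\Ric(g_1)\geq\eps\,\Sc(g_1)\,g_1>0$ for some $\eps>0$, and $\partial^j(g_1-g_E)=O(r^{-5-j})$ on the end for all $j\geq 0$;
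\item $\Ric(g_2)\geq0$, $\Ric(g_2)>0$ on a non-empty open set, and $g_2=g_E$ outside a compact set.
\end{itemize}
\end{theorem}

Thus Problem \ref{problem} has a negative answer, even when the curvature decays like $r^{-7}$.

\begin{remark}
An ALE K\"ahler manifold with $\Ric\geq0$ is Ricci flat by Ni--Shi--Tam \cite{NST}, and Liu \cite{Liu} extended this to more general Ricci-flat cones. The metric $g_2$ shows that, in Riemannian geometry, even an exactly flat end does not suffice. The closest earlier examples we know are those of Zhou \cite{Zhou}. They have $\Ric\geq0$ and are asymptotic to cones over $\Sp^3_\delta/\Gamma$ with small radius $\delta$, so by Corollary \ref{four} they are not pinched. Our pinched example is four-dimensional, and we do not decide whether there are such examples with $n\geq5$ and $0<\AVR\leq v_n$.
\end{remark}

Section 2 collects the tools and ends with the proof of Proposition \ref{improve}. Section 3 contains the proofs of the theorems, which go as follows. For Proposition \ref{improve}, we treat the Einstein tensor as one treats a stationary varifold in the monotonicity formula. Pinching makes it behave like a varifold of dimension $n-2+\alpha_0$. For Theorems \ref{codim} and \ref{gap}, we use this gain in the blow-up arguments of Anderson \cite{An} and Cheeger--Naber \cite{CN}. On a split or conical limit the Bochner formula kills one component of the Ricci tensor, and pinching kills the others. For Theorem \ref{example}, we take a quotient of a Gibbons--Hawking space with cone angle $\pi$ along compact surfaces. Opening these angles slightly pays for positive Ricci curvature in three directions, and a Schwarzschild-type surgery supplies the fourth. Conformal changes then spread the positivity and allow us to remove the cone angles.

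\section{Preliminaries and Notations}

Manifolds are connected. The letters $C,c$ denote positive constants which may change from line to line. Taking traces, we see that an $(\eps,K)$-pinched metric has $\Sc\geq-2nK$, and hence
\begin{equation}\label{algebra}
\Ric\geq-2Kg,\qquad|\Ric|\leq\Sc+4nK,\qquad\Ric\geq(\eps|\Ric|-3K)g.
\end{equation}
We write $T=\frac12\Sc\,g-\Ric$. By the Bianchi identity, the linearization $T'(h)$ of $T$ at $g_E$ is divergence free for every symmetric tensor $h$.

\subsection{Ricci Limit Spaces}

Let $(X,p)$ be a limit of complete manifolds $(M_i^n,g_i,p_i)$ with $\Ric\geq-Cg_i$ and $\vol B(p_i,1)\geq v>0$. A point of $X$ is regular if its tangent cones are $\R^n$, and singular otherwise. A harmonic map $u:B(x,r)\to\R^k$ is $\eta$-splitting if $|\nabla u|\leq1+\eta$ and the averages of $|\langle\nabla u^a,\nabla u^b\rangle-\delta^{ab}|^2$ and $r^2|\nabla^2u^a|^2$ are less than $\eta^2$. We use the following results of Colding and Cheeger--Colding \cite{Co,CC1,CC2}; see also \cite{CN}.

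\begin{itemize}
\item[(a)] Volumes of balls converge to the Hausdorff measure $\mathcal H^n$ of the limit balls. If $\Ric\geq-o(1)$ and $\vol B(p_i,R)\to\omega_nR^n$ for every $R$, then $X=\R^n$.
\item[(b)] Tangent cones of $X$ are metric cones over compact length spaces. So are the asymptotic cones of a manifold with $\Ric\geq0$ and $\AVR>0$. A point with one Euclidean tangent cone is regular. The set of points at which no tangent cone splits off $\R^{k+1}$ has dimension at most $k$. A tangent cone which splits off $\R^{n-2}$ is $\R^{n-2}\times C(\Sp^1_L)$, with a circle of length $L\leq2\pi$.
\item[(c)] Suppose that $\Ric\geq-o(1)$. If $X=\R^k\times S$, the projection to $\R^k$ is, on each ball, a uniform limit of $o(1)$-splitting maps. Conversely, maps which vanish at $p_i$ and are $o(1)$-splitting on each fixed ball subconverge to such a projection. If $X$ is a cone with vertex $p$, then $d(p,\cdot)^2$ is, on each ball, a uniform limit of solutions of $\Delta h_i=2n$.
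\end{itemize}

The next theorem requires only a lower Ricci bound.

\begin{theorem}[Slicing Theorem, \cite{CN}]\label{slicing}
For every $\eta>0$ there is $\delta(n,\eta)>0$ with the following property. Suppose that $\Ric\geq-\delta g$ and that $u:B(p,2)\to\R^{n-2}$ is $\delta$-splitting, with $u(p)=0$. Then for all $s\in B_1\subset\R^{n-2}$ outside a set of measure less than $\eta$, all $x\in u^{-1}(s)\cap B(p,1)$ and all $0<r\leq c(n)$, there is $A\in GL(n-2)$ such that $A\circ u$ is $\eta$-splitting on $B(x,r)$.
\end{theorem}

\subsection{Conformal Deformations}

In dimension $n\geq3$, set
$$P(\psi)=(n-2)\nabla^2\psi+(\Delta\psi)g,\qquad Q(\psi)=P(\psi)-(n-2)|d\psi|^2g.$$
Then
\begin{equation}\label{conformal}
\Ric(e^{-2\psi}g)=\Ric(g)+Q(\psi)+(n-2)d\psi\otimes d\psi.
\end{equation}
Since $Q$ is concave and $Q(0)=0$, for $\tau,\tau'\geq0$ with $\tau+\tau'\leq1$ we have
\begin{equation}\label{concave}
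\Ric(e^{-2(\tau\psi+\tau'\psi')}g)\geq\Ric(g)+\tau Q(\psi)+\tau'Q(\psi').
\end{equation}
The following lemma is a variant of the deformations of Aubin and Ehrlich \cite{Eh}.

\begin{lemma}\label{spread}
Let $(Y,g)$ be a non-compact manifold, possibly incomplete, let $U\subset Y$ be open and non-empty, and let $D\subset Y$ be compact. There is $\psi\in C_c^\infty(Y)$ with $Q(\psi)\geq0$ on $Y\setminus U$ and $Q(\psi)>0$ on $D\setminus U$. The same $\psi$ works for all metrics sufficiently $C^1$-close to $g$ on its support. If a finite group of isometries preserves $U$ and $D$, then $\psi$ can be chosen invariant.
\end{lemma}

\begin{proof}
Choose a connected, relatively compact smooth domain $\Omega\supset D$ which meets $U$. Take a Morse function $u$ on $\overline\Omega$ which is positive in $\Omega$ and vanishes on $\partial\Omega$ with $du\neq0$ there. After a compactly supported diffeomorphism of $\Omega$, all its critical points lie in $U$. Let $\psi=e^{-A/u}$, extended by zero. On $\Omega\setminus U$ we have $|du|\geq c$, so for large $A$
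$$P(\psi)\geq\Big[\Big(\frac{A^2}{u^4}-\frac{2A}{u^3}\Big)|du|^2-\frac{CA}{u^2}\Big]\psi g\geq\frac{cA^2}{u^4}\psi g,\qquad|d\psi|^2\leq\frac{CA^2}{u^4}\psi^2.$$
The constants are uniform for nearby metrics, and $\sup\psi\to0$ as $A\to\infty$. This gives the inequalities. By concavity, they survive averaging over the group.
\end{proof}

\subsection{Cone Angles}\label{angles}

Fix $\lambda=9/10$ for the rest of the paper. Let $\Sigma$ be a submanifold of codimension two with oriented normal bundle. Give this bundle a Euclidean structure and a metric connection, and identify a neighborhood of $\Sigma$ with a disc bundle. Let $\rho$ be the radius and $\theta$ the connection form, of period $2\pi$. We write $k=O_2(\rho)$ if, locally along $\Sigma$, the components of $k$ in smooth coordinates satisfy $|\partial^jk|\leq C\rho^{1-j}$ for $j=0,1,2$.

\begin{definition}
A smooth metric on the complement of $\Sigma$ has an edge of angle $2\pi\beta$ along $\Sigma$ if, for some choice of the data above,
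\begin{equation}\label{edge}
g=e^{-2b\rho^\lambda}\big(g_\Sigma+d\rho^2+\beta^2\rho^2\theta^2\big)+O_2(\rho),
\end{equation}
where $g_\Sigma$ is a metric on $\Sigma$, and $\beta>0$ and $b\geq0$ are smooth functions on $\Sigma$.
\end{definition}

Suppose that $\Sigma$ is the fixed set of an involution preserving $g$, and use only equivariant identifications. Two of them differ by a map $(y,\xi)\mapsto(y+O(|\xi|^2),L(y)\xi+O(|\xi|^3))$ with $L(y)$ linear. The Euclidean structure is determined by $g$, and a change of connection contributes $O_2(\rho)$. Hence \eqref{edge} can be checked locally along $\Sigma$. It holds with $\beta=1$ and $b=0$ where $g$ is smooth. The quotient by the involution is a smooth manifold with an edge of angle $\pi\beta$.

\begin{lemma}\label{smooth}
Let $\Sigma$ be a closed, possibly disconnected, surface in a four-manifold $M$. Let $g$ have an edge along $\Sigma$ with $\frac25<\beta<1$. Suppose that $\Ric\geq0$ on $M\setminus\Sigma$ and $\Ric>0$ at some point. Then $M$ has a smooth metric with $\Ric\geq0$, and $\Ric>0$ at some point, which equals $g$ outside a compact set.
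\end{lemma}

\begin{proof}
For $\delta\geq0$ put $\sigma=(\rho^2+\delta^2)^{1/2}$ and
$$\bar g_\delta=g_\Sigma+d\rho^2+f^2\theta^2,\qquad f=\beta\rho+(1-\beta)\delta\tanh(\rho/\delta),$$
with $f=\beta\rho$ if $\delta=0$. For $\delta>0$, the function $f$ is odd in $\rho$ and $f_\rho=1$ on $\Sigma$, so $\bar g_\delta$ is smooth across $\Sigma$. By the formulas for a circle bundle over $\Sigma\times(0,\infty)$, its Ricci tensor near $\Sigma$ has three kinds of terms. These are the term $-f_{\rho\rho}/f\geq0$ in the two normal directions, the mixed term $-\nabla^\Sigma f_\rho/f=-\tanh^2(\rho/\delta)\nabla\beta/f$, and uniformly bounded terms. Thus $\Ric(\bar g_\delta)\geq-C\sigma^{-1}\bar g_\delta$.

The non-zero eigenvalues of $\nabla^2\sigma^\lambda$ are $\lambda\sigma^{\lambda-2}$ times
$$1+(\lambda-2)\frac{\rho^2}{\sigma^2}\geq-\frac1{10}\qquad\text{and}\qquad\frac{\rho f_\rho}f\geq\beta>\frac25.$$
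So $P(\sigma^\lambda)\geq\frac\lambda{10}\sigma^{\lambda-2}\bar g_\delta$. If $b>0$ on $\Sigma$, then \eqref{conformal} gives, for small $\sigma$,
\begin{equation}\label{edgepositive}
\Ric(e^{-2b\sigma^\lambda}\bar g_\delta)\geq(c\sigma^{\lambda-2}-C\sigma^{-1})\bar g_\delta\geq c\sigma^{\lambda-2}\bar g_\delta,
\end{equation}
with constants independent of $\delta$.

We first arrange that $b>0$. Let $\psi'$ equal $\rho^\lambda$ near $\Sigma$, be smooth elsewhere, and have compact support. The Christoffel symbols of $g$ and $\bar g_0$ differ by $O(\rho^{\lambda-1})$, so $Q(\psi')>0$ with respect to $g$ on some set $\{0<\rho<\rho_1\}$. Take $\psi$ from Lemma \ref{spread} on $M\setminus\Sigma$, with $U$ relatively compact in $\{\Ric>0\}$ and $D=\operatorname{supp}\psi'\setminus\{\rho<\rho_1\}$. For $\tau'\ll\tau\ll1$, the metric in \eqref{concave} has $\Ric\geq0$, and $b$ is replaced by $b+\tau'$.

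A perturbation of size $O_2(\rho)$ changes the Ricci tensor by $O(\rho^{-1})$, which \eqref{edgepositive} absorbs. Cutting off the remainder in \eqref{edge} at a scale $\rho_0$ preserves the bound $O_2(\rho)$ uniformly in $\rho_0$. So, for small $\rho_0$, we may assume that $g=e^{-2b\rho^\lambda}\bar g_0$ on $\{\rho\leq\rho_0\}$. As $\delta\to0$, the smooth metrics $e^{-2b\sigma^\lambda}\bar g_\delta$ have positive Ricci curvature on this set and converge smoothly to $g$ on $\{\rho_0/2\leq\rho\leq\rho_0\}$. We interpolate there.
\end{proof}

\subsection{Proof of Proposition \ref{improve}}

Fix a point of $B_{3/4}$. After an affine change of coordinates with bounded distortion, it is the origin and $g(0)=g_E$. Then $|g-g_E|\leq Cr^\alpha$ on $B_{2r}$ for $r\leq r_0=r_0(n)$. Put $v^{ij}=g^{ij}-\delta^{ij}$ and $E=|\partial g|^2+|\Ric|$. The Bochner formula reads
\begin{equation}\label{bochner}
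\Delta_gv^{ij}=F^{ij}:=2\langle\nabla^2x^i,\nabla^2x^j\rangle+2\Ric(\nabla x^i,\nabla x^j).
\end{equation}
The Hessians of the coordinates are minus the Christoffel symbols. Hence $|F|\leq CE$, and $\sum_iF^{ii}\geq cE-C$ by \eqref{algebra}.

Let $\varphi$ be a non-increasing cutoff function, equal to $1$ on $[0,1]$ and supported in $[0,2)$, and let $\varphi_r=\varphi(|x|/r)$. In harmonic coordinates $\Delta_g=g^{kl}\partial_k\partial_l$, so $|\Delta_g\varphi_r|\leq Cr^{-2}$. We integrate against $\varphi_r$, first the trace of \eqref{bochner} and then the identity $\frac12\Delta_g|v|^2=|\nabla v|^2+v\cdot F$, where $v$ is viewed as a matrix of functions. This gives
\begin{equation}\label{first}
\int_{B_r}E\leq Cr^{n-2+\alpha},\qquad\int_{B_r}|\partial g|^2\leq Cr^{n-2+2\alpha}.
\end{equation}
We decrease $r_0$ so that these estimates hold on all the balls used below.

Next we use the Bianchi identity. Freezing the coefficients of the second derivatives in $T$, we write
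$$T_{ij}=T'(g-g_E)_{ij}+\partial_kA^k_{ij}+O(|\partial g|^2),\qquad|A|\leq C|g-g_E||\partial g|.$$
The first term is divergence free. For $\xi=\varphi_r\,x$, estimate \eqref{first} and the Cauchy--Schwarz inequality therefore give
\begin{equation}\label{conserve}
\Big|\int T_{ij}\partial_i\xi^j\,dx\Big|\leq Cr^{n-2+2\alpha}.
\end{equation}
With $t=|x|/r$ and $\nu=x/|x|$, the integrand is $\varphi(t)\sum_iT_{ii}+t\varphi'(t)T(\nu,\nu)$. The trace of $T$ and the pinching condition give
$$\sum_iT_{ii}\geq\frac{n-2}2\Sc-Cr^\alpha|\Ric|,\qquad T(\nu,\nu)\leq\Big(\frac12-\eps\Big)\Sc+Cr^\alpha|\Ric|+C.$$
Let $I(r)=\int\varphi_r\,\Sc\,dx$, so that $rI'(r)=-\int t\varphi'(t)\Sc\,dx$. Since $\varphi'\leq0$, we obtain from \eqref{first} and \eqref{conserve}
$$\frac{n-2}2I-\Big(\frac12-\eps\Big)rI'\leq Cr^{n-2+2\alpha}.$$
As $\frac{n-2}{1-2\eps}=n-2+\alpha_0$, this says that $(r^{2-n-\alpha_0}I)'\geq-Cr^{2\alpha-\alpha_0-1}$. Integrating from $r$ to $r_0$ and using $2\alpha<\alpha_0$, we get $I(r)\leq Cr^{n-2+2\alpha}$. By \eqref{algebra} and \eqref{first},
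\begin{equation}\label{second}
\int_{B_r}E\leq Cr^{n-2+2\alpha}.
\end{equation}
This proves the first assertion, since larger radii follow by covering.

For the second, write \eqref{bochner} as
$$\Delta_{g_E}v=\partial_k\big((\delta^{kl}-\sqrt g\,g^{kl})\partial_lv\big)+\sqrt g\,F,$$
and let $w$ be the Euclidean harmonic function on $B_r$ with the boundary values of $v$. We use the energy estimate for the first term on the right, and the bound $C|x-y|^{1-n}$ for the gradient of the Green function of the ball for the second. Then
$$\int_{B_r}|\partial(v-w)|\leq Cr^{n/2+\alpha}\|\partial v\|_{L^2(B_r)}+Cr\int_{B_r}E\leq Cr^{n-1+2\alpha}.$$
Thus $J(r)=\int_{B_r}|\partial v|$ satisfies $J(s)\leq C(s/r)^nJ(r)+Cr^{n-1+2\alpha}$ for $s\leq r$. Since $2\alpha<1$, the standard iteration lemma gives $J(r)\leq Cr^{n-1+2\alpha}$. The center was arbitrary, so Morrey's Dirichlet growth theorem \cite[Chapter III]{Gi} bounds $[g]_{C^{2\alpha}(B_{1/2})}$. \qed

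\section{Proof of Theorems}

\subsection{Proof of Theorem \ref{codim}}

Let $r_h(x)$ be the supremum of those $r$ for which there is a harmonic chart $\Phi:B_r\to M$ with
$$\Phi(0)=x,\qquad\tfrac12g_E\leq\Phi^*g\leq2g_E,\qquad r^\eps[\Phi^*g]_{C^\eps}\leq1.$$
It is positive, and restricting charts shows that $r_h(y)\geq r_h(x)-2d(x,y)$.

Consider a sequence as in the theorem, and points $y_i\to y\in X$ with $r_h(y_i)\geq c$. By Proposition \ref{improve}, the metrics are bounded in $C^{2\eps}$ in smaller charts, so they subconverge in $C^\eps$. Hence $X$ is a Riemannian manifold with a H\"older metric near $y$, and $y$ is regular. By the Schauder estimates for $g^{kl}\partial_k\partial_l$, uniformly convergent solutions of $\Delta f_i=\mathrm{const}$ converge in $C^{2,\eps}$ in these charts. This applies in particular to the transition maps. So, as usual \cite{An}, the charts patch to embeddings of compact sets of such points into $M_i$, under which such solutions converge in $C^2$.

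We call a non-collapsed limit of complete $(\eps,K_i)$-pinched manifolds with $K_i\to0$ a \emph{blow-up limit}. By a diagonal argument, the tangent cones of $X$, and those of any blow-up limit, are blow-up limits.

\begin{lemma}\label{euclid}
Suppose that $K_i\to0$, that $(M_i,x_i)\to\R^n$, and that $r_h\geq c(R)>0$ on $B(x_i,R)$ for each $R$ and all large $i$. Then $r_h(x_i)\to\infty$.
\end{lemma}

\begin{proof}
Fix a large $R$. By (c), there are harmonic maps $u_i:B(x_i,3R)\to\R^n$, with $u_i(x_i)=0$, which converge to the identity. In the charts above they converge in $C^{2,\eps}$ to a local isometry. So on $B(x_i,2R)$ they are local diffeomorphisms, injective on balls of a uniform radius. Being Gromov--Hausdorff approximations, they embed $B(x_i,2R)$ for large $i$, and the images contain $B_R$. Finally $(u_i)_*g_i\to g_E$ in $C^\eps(B_R)$. Thus $r_h(x_i)\geq R$ for large $i$.
\end{proof}

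\begin{lemma}\label{regular}
If $y\in X$ is regular and $y_i\to y$, then $\liminf r_h(y_i)>0$.
\end{lemma}

\begin{proof}
Suppose that $r_h(y_i)\to0$ along a subsequence, and put $L_i=r_h(y_i)^{-1/2}$. Start from $z=y_i$. As long as $B(z,L_ir_h(z))$ contains a point where $r_h<r_h(z)/2$, move $z$ to that point. The process stops at a point $z_i$ with $d(y_i,z_i)\leq2/L_i$. Rescale so that $r_h(z_i)=1$. Then $r_h\geq\frac12$ on $B(z_i,L_i)$. The volume density at $y$ is $1$, so (a) and the Bishop--Gromov inequality show that the rescaled manifolds converge to $\R^n$. This contradicts Lemma \ref{euclid}.
\end{proof}

Therefore the regular set is open and is covered by the limit charts. Applying Proposition \ref{improve} finitely many times on smaller balls, we see that its metric is locally $C^\alpha$ for every $\alpha<\alpha_0$.

\begin{lemma}\label{ricciflat}
If a blow-up limit splits off a line or is a metric cone, then its regular set is smooth and Ricci flat.
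\end{lemma}

\begin{proof}
In the first case let $f$ be the linear coordinate and $a=0$. In the second let $f=\frac12d(p,\cdot)^2$ and $a=1$, where $p$ is the vertex. We may work away from $p$, since a cone with regular vertex is $\R^n$. In a limit chart, $\frac12|\nabla f|^2-af$ is a constant $a'$, and $|\nabla f|\geq c$. Moreover $\Delta f=an$ weakly, because translations preserve $\mathcal H^n$ and dilations scale it with exponent $n$.

On a coordinate ball, solve $\Delta_{g_i}f_i=an$ with the boundary values of $f$. Then $f_i\to f$ in $W^{1,2}$, and hence locally in $C^2$. For a test function $\varphi\geq0$, the Bochner formula and $|\nabla^2f_i|^2\geq a^2n$ give
$$\int\varphi\,\Ric(\nabla f_i,\nabla f_i)\leq\int\Big(\frac12|\nabla f_i|^2-af_i-a'\Big)\Delta_{g_i}\varphi\longrightarrow0.$$
By the last inequality in \eqref{algebra}, $\Ric(g_i)\to0$ in $L^1_{loc}$.

Let $v_i$ and $v$ be the matrices in \eqref{bochner} for $g_i$ and for the limit metric. By \eqref{first}, $v_i$ is locally bounded in $W^{1,2}$ and $\Delta_{g_i}v_i$ in $L^1$. Since $v_i\to v$ uniformly, testing with $\varphi(v_i-v)$ shows that $v_i\to v$ strongly in $W^{1,2}_{loc}$. So $v$ is a weak solution of \eqref{bochner} without the Ricci term. This is a diagonal elliptic system with quadratic growth in the gradient, and its H\"older continuous weak solutions are smooth \cite[Chapter VI]{Gi}. The coordinates are still harmonic, so comparison with \eqref{bochner} shows that the limit is Ricci flat.
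\end{proof}

By (b), it remains to exclude two kinds of cones as blow-up limits. We follow \cite[Section 5]{CN}, with the lemmas above in place of a two-sided Ricci bound. We need the following observation.

\begin{itemize}
\item[$(*)$] Suppose that harmonic maps $u_i$ converge to the projection $\R^k\times S\to\R^k$, that $s_i\to0$, and that $(0,y)$ is regular. Then $(0,y)$ is a limit of points of $u_i^{-1}(s_i)$.
\end{itemize}

Indeed, in a chart at $(0,y)$ the maps $u_i$ converge in $C^2$ to a submersion.

\medskip
\noindent\textbf{Case 1:} $(M_i,p_i)\to\R^{n-2}\times C(\Sp^1_L)$ with $L<2\pi$, where $p_i$ converges to the vertex $p$.

Take splitting maps $u_i$ from (c). Choose values $s_i\to0$ for which Theorem \ref{slicing} holds with $\eta_i\to0$. Let $x_i$ minimize $r_h$ on $u_i^{-1}(s_i)\cap\overline B(p_i,\frac12)$, and put $r_i=r_h(x_i)$. Since $p$ is singular, $r_h(p_i)\to0$. By $(*)$, the distance from $p_i$ to the slice tends to zero, so $r_i\to0$. Lemma \ref{regular} then shows that $x_i\to p$.

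Choose $R_i\to\infty$ with $R_ir_i\to0$ and $\eta_iR_i^n\to0$. Apply Theorem \ref{slicing} on $B(x_i,R_ir_i)$, and rescale by $r_i^{-1}$. We obtain maps $w_i=A_i(u_i-s_i)/r_i$ which are $o(1)$-splitting on every fixed ball. By (c), the rescaled manifolds subconverge to a blow-up limit $\R^{n-2}\times S$, and $w_i$ converges to the projection. On each fixed ball, $r_h\geq1$ along $w_i^{-1}(0)$ for large $i$.

After passing to a subsequence, the sets $w_i^{-1}(0)$ converge to a non-empty closed subset of $\{0\}\times S$ consisting of regular points. By $(*)$ this subset is also open, so it is all of $\{0\}\times S$. Hence every point of $\R^{n-2}\times S$ is regular. By Lemma \ref{ricciflat}, $S$ is a complete flat surface. The limit has Euclidean volume growth by the Bishop--Gromov inequality, so it is $\R^n$. Lemmas \ref{regular} and \ref{euclid} now contradict $r_h(x_i)=1$.

\medskip
\noindent\textbf{Case 2:} $(M_i,p_i)\to\R^{n-3}\times C(Y)\neq\R^n$.

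Away from $\R^{n-3}\times\{\text{vertex}\}$, the tangent cones split off $\R^{n-2}$, so these points are regular by Case 1. By Lemma \ref{ricciflat}, $Y$ is a smooth closed surface of curvature one. It is not $\Sp^2$, so it is $\mathbb{RP}^2$. Take $u_i$ and $h_i$ on $B(p_i,2)$ from (c), and regular values $s_i\to0$ of $u_i$. Near $\{0\}\times Y$, the maps $(u_i,h_i)$ converge in $C^2$ to a submersion. So, for large $i$, the set $\{u_i=s_i,\ h_i\leq1\}$ is a compact three-manifold whose boundary is diffeomorphic to $\mathbb{RP}^2$. This is impossible, as $\mathbb{RP}^2$ has odd Euler characteristic.

\medskip
Thus no tangent cone at a singular point splits off $\R^{n-3}$, and (b) completes the proof. \qed

\subsection{Proof of Theorem \ref{gap}}

An asymptotic cone $X$ of $M$ is a blow-up limit and a metric cone. The first assertion follows from Theorem \ref{codim} and Lemma \ref{ricciflat}.

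Suppose that $M$ is not $\R^n$. Then $\AVR(M)<1$, so $X\neq\R^n$. Whenever a cone $\R^k\times C(Z)$ has a singular point outside $\R^k\times\{\text{vertex}\}$, pass to a tangent cone there. This cone is not Euclidean and splits off $\R^{k+1}$, and its volume ratio is no smaller, by the Bishop--Gromov inequality. Starting from $X$, we arrive at a blow-up limit $\R^k\times C(Z)$ whose singular set is exactly $\R^k\times\{\text{vertex}\}$. Theorem \ref{codim} gives $m:=n-k-1\geq3$. By Lemma \ref{ricciflat}, $Z$ is a smooth closed manifold with $\Ric_Z=(m-1)g_Z$, and it is not the unit sphere. Hence
$$\AVR(M)\leq\vol(Z)/\vol(\Sp^m)\leq v_n.$$
This proves the second assertion. \qed

\subsection{Proof of Corollary \ref{four}}

The singular set of an asymptotic cone has dimension zero and is invariant under dilations, so it contains at most the vertex. The cross section is then an Einstein three-manifold, that is, a space form $\Sp^3/\Gamma$, and $\AVR(M)=1/|\Gamma|$.

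Let $u$ be the minimal positive Green function of $M$ with pole $p$. By \cite{CM}, $d(p,\cdot)^2u$ has a positive limit at infinity. So along any sequence defining an asymptotic cone, the rescaled functions $u$ converge to $cr^{-2}$ on annuli. The convergence is $C^2$ in harmonic charts. It follows that $u$ has no critical points outside a compact set, and that its distant level sets are diffeomorphic to $\Sp^3/\Gamma$. This describes the end. Under either of the last two hypotheses $\Gamma$ is trivial. Then $\AVR(M)=1$ and $M=\R^4$. \qed

\subsection{Proof of Theorem \ref{example}}

Let $W\subset O(3)$ be the group of signed permutation matrices. Let $G\cong\mathbb Z_2\times\mathbb Z_2$ be the subgroup generated by the rotations by $\pi$ about the coordinate axes. Write $\mathcal A$ for the union of the axes, and $(\rho_i,\theta_i,x_i)$ for cylindrical coordinates about the $i$-th axis. In Steps 1 and 2, $r=|x|$ and $\rho=\min_i\rho_i$.

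\medskip
\noindent\textbf{Step 1: A metric on $\R^3$ with edges.}

\begin{lemma}\label{base}
There is a $W$-invariant metric $\gamma$ on $\R^3\setminus\mathcal A$ with $\Ric\geq0$ and the following properties.
\begin{itemize}
\item It extends smoothly to $\{r>9\}$, and is Euclidean on $\{r\geq R_0\}$ for some $R_0>9$.
\item It has an edge along each open half-axis, with $|\beta-1|<\frac15$.
\item For $r\leq\frac18$ it equals $e^{-2t(\log r+r^2)}(dr^2+r^2k)$, where $0<t<\frac12$ and $k$ is a metric on $\Sp^2\setminus\mathcal A$ whose Gauss curvature satisfies $\inf K_k>(1-t)^2$.
\end{itemize}
\end{lemma}

\begin{proof}
For a symmetric tensor $S$ on $\R^3$ put $\widehat S=(\tr S)g_E-S$. The linearized Ricci tensor is $\Ric'(h)=\widehat{T'(h)}$. If $S\geq0$ then $\widehat S\geq0$, and $\widehat S>0$ where $S$ has rank at least two. We first solve a linear problem. In mechanical terms, we stretch strings between the axes and balance their tension by a compression of the axes.

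\emph{The strings.} Choose a smooth $W$-invariant function $\phi\geq0$, not identically zero, with support in $\{a:3<|a_j|<6\text{ for all }j\}$. For $a\in\R^3$ let $v_i=a_ie_i-a/3$, so that $v_1+v_2+v_3=0$. Define a tensor $\mu\geq0$ by its action on test tensors:
$$\int\langle\mu,S\rangle=\sum_{i=1}^3\int_{\R^3}\int_0^1S_{a/3+uv_i}(v_i,v_i)\,du\,\phi(a)\,da.$$
It is supported in $\{1\leq r\leq6\}$. The map $a\mapsto a/3+uv_i$ is linear with determinant $(1+2u)(1-u)^2/27$. On the image of $\operatorname{supp}\phi$, the distance $\rho_i$ is comparable to $1-u$. Hence $\mu$ has a density which is smooth off $\mathcal A$, and $|\mu|\leq C/\rho$. At a point $a/3$ with $\phi(a)>0$ it has rank at least two. So $\widehat\mu\geq cg_E$ on a non-empty $W$-invariant open set $U$, relatively compact in $\{1<r<6\}\setminus\mathcal A$.

Let $X$ be a test vector field. Using $\sum v_i=0$ and the symmetry of $\phi$, we find
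\begin{equation}\label{divmu}
\int\langle\mu,\nabla X\rangle=\sum_i\int\langle v_i,X(a_ie_i)\rangle\phi(a)\,da=-2\pi\sum_i\int_\R\kappa'(z)X^i(ze_i)\,dz,
\end{equation}
where
$$\kappa(z)=\frac1{3\pi}\int_{\{a_1>z\}}a_1\phi(a)\,da.$$
The function $\kappa$ is smooth and even. It is constant for $|z|\leq3$ and zero for $|z|\geq6$.

\emph{The cone angles.} Let $\chi_1$ be a cutoff function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put
$$h_0=2\sum_i\kappa(x_i)\chi_1(\rho_i)\rho_i^2\,d\theta_i^2,\qquad\mu_0=T'(h_0)\ \text{ on }\R^3\setminus\mathcal A.$$
For a metric $d\rho^2+dz^2+f(\rho,z)^2d\theta^2$, the non-zero components of $T$ are
$$T_{\rho\rho}=-f_{zz}/f,\qquad T_{zz}=-f_{\rho\rho}/f,\qquad T_{\rho z}=f_{\rho z}/f.$$
We linearize at $f=\rho$ in the direction $\kappa(z)\chi_1(\rho)\rho$. This shows that $\mu_0$ is supported in $\{1\leq r\leq7\}$. Near its own axis, each summand has components $(\rho\rho,zz,\rho z)$ equal to $(-\kappa'',0,\kappa'/\rho)$. It is divergence free off the axis. Integrating by parts outside a thin tube, we see that $\int\langle\mu_0,\nabla X\rangle$ also equals the right side of \eqref{divmu}. Thus $S=\mu-\mu_0$ is divergence free on all of $\R^3$ as a distribution, and $|S|\leq C/\rho$.

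\emph{The linear solution.} Let $S_\delta$ be the convolution of $S$ with a radial mollifier of radius $\delta<\frac14$. Then $|S_\delta|\leq C/\rho$ uniformly, and $S_\delta\to S$ locally uniformly off $\mathcal A$. Since $2-\lambda>1$,
\begin{equation}\label{mollify}
\sup\rho^{2-\lambda}|S_\delta-S|\to0\quad\text{as }\delta\to0.
\end{equation}
Let $h_1$ be the Newtonian potential solving $\Delta h_1=-2\widehat{S_\delta}$. From $\operatorname{div}S_\delta=0$ we get $\operatorname{div}h_1=\frac12d\tr h_1$, and so $\Ric'(h_1)=\widehat{S_\delta}$.

In dimension three the Ricci tensor determines the curvature. So the linearized curvature of $h_1$ vanishes on the simply connected sets $\{r<\frac34\}$ and $\{r>\frac{29}4\}$. By Saint-Venant's theorem, $h_1$ is a Lie derivative of $g_E$ on each of them. We average the two vector fields over $W$, cut them off, and subtract the resulting Lie derivatives. Then $h_1$ is smooth, $W$-invariant and supported in $\{\frac12\leq r\leq8\}$. The tensor $h=h_0+h_1$ satisfies
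$$\Ric'(h)=\widehat\mu+\widehat{S_\delta-S}\quad\text{off }\mathcal A.$$

\emph{Strict positivity.} Choose radial cutoff functions $\chi_0,\chi_2$. The first equals $1$ on $\{r\leq\frac14\}$ and is supported in $\{r<\frac12\}$. The second equals $1$ on $\{\frac12\leq r\leq8\}$ and is supported in $\{\frac14<r<9\}$. Put
$$\psi_2=\chi_0(\log r+r^2)+\chi_2^2\sum_i\rho_i^\lambda,\qquad w=1+\chi_2^2\sum_i\rho_i^{\lambda-2}.$$
In $\R^3$ we have $P(\log r)\geq0$, $P(r^2)=8g_E$ and $P(\rho_i^\lambda)\geq\lambda(2\lambda-1)\rho_i^{\lambda-2}g_E$. The cross terms $O(\chi_2\rho_i^{\lambda-1})$ are absorbed by Young's inequality. So $P(\psi_2)\geq8g_E$ for $r\leq\frac14$, and $P(\psi_2)\geq(cw-C)g_E$ on $D=\{\frac14\leq r\leq9\}$.

Let $\psi_1$ be the $W$-invariant function given by Lemma \ref{spread} on the Euclidean region $\{r>\frac18\}$, for $U$ and $D$. Fix $\psi=\tau\psi_1+\tau'\psi_2$ with $\tau'\ll\tau\ll1$. Then $\widehat\mu+P(\psi)\geq cw\,g_E$ on $\Omega=\{\frac18\leq r\leq9\}\setminus\mathcal A$. By \eqref{mollify}, we can now fix $\delta$ so small that
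\begin{equation}\label{linear}
\Ric'(h)+P(\psi)\geq cw\,g_E\quad\text{on }\Omega.
\end{equation}

\emph{The nonlinear terms.} Set $\gamma=e^{-2s\psi}(g_E+sh)$ for small $s>0$. We claim that
\begin{equation}\label{nonlinear}
\Ric(\gamma)=s\big(\Ric'(h)+P(\psi)\big)+O(s^2w)\quad\text{on }\Omega.
\end{equation}
This needs proof only near an axis, say the $z$-axis. By invariance under the rotation by $\pi/2$,
\begin{equation}\label{nearaxis}
g_E+sh=A(z)dz^2+B(z)(d\rho^2+\rho^2d\theta^2)+2s\kappa(z)\rho^2d\theta^2+sh_2,
\end{equation}
where $A,B=1+O(s)$, and $h_2$ is smooth and vanishes on the axis. The terms of order $\rho^{-2}$ in the curvature are obtained by freezing $z$ and dropping $h_2$. They vanish for every $s$, because the frozen metric is flat. The remaining terms, and their derivatives in $s$, are $O(\rho^{-1})$. Hence $\Ric(g_E+sh)=s\Ric'(h)+O(s^2/\rho)$. This suffices for $\frac12\leq r\leq8$, and $h=0$ for $r\geq8$.

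For $r\leq\frac12$ we have $g_E+sh=dr^2+r^2k$, whose Ricci tensor is $(K_k-1)k$. Near a point of $\Sp^2\cap\mathcal A$, the metric $k$ is, by symmetry, a flat cone plus a smooth tensor vanishing to second order. So $K_k$ and its derivatives in $s$ are bounded. As $\Ric'(h)=0$ in this region, $K_k=1+O(s^2)$, which again suffices.

It remains to treat the conformal factor. The Christoffel symbols of \eqref{nearaxis} are $O(s/\rho)$, and those with upper index $z$ are $O(s)$. Smooth $W$-invariant functions have derivatives $O(\rho)$ in the directions normal to the axis, so the normal derivatives of $\psi$ are $O(\rho w)$. Also $|\partial^2\psi|+|d\psi|^2\leq Cw$. Now \eqref{conformal} gives \eqref{nonlinear}.

By \eqref{linear} and \eqref{nonlinear}, $\Ric(\gamma)>0$ on $\Omega$ for small $s$. For $r\geq9$ we have $\gamma=e^{-2s\tau\psi_1}g_E$, so $\Ric(\gamma)\geq0$ by \eqref{concave}. The edge condition follows from \eqref{nearaxis}, with $\beta^2=1+2s\kappa/B$.

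For $r\leq\frac18$ the metric has the stated form with $t=s\tau'$, and $K_k\geq1-Cs^2>(1-t)^2$. Putting $a=r^{1-t}e^{-tr^2}$, we can write it as
\begin{equation}\label{warped}
\gamma=q^{-2}da^2+a^2k,\qquad q=1-t-2tr^2.
\end{equation}
Here $c\leq q<1-t$ and $q_a<0$. The Ricci eigenvalues are $-2qq_a/a$ and $(K_k-q^2-aqq_a)/a^2$, and both are positive.
\end{proof}

\noindent\textbf{Step 2: Positivity in the fourth direction.}
We perform a surgery on the product of $\gamma$ with a circle. It is of the type introduced by Sha--Yang \cite{SY}, and is modelled on the Riemannian Schwarzschild metric. Let $a_2$ be the value of $a$ at $r=\frac18$. Let $\chi(a)$ be a non-increasing cutoff function, equal to $1$ for $a\leq a_1=a_2/2$ and to $0$ near $a_2$. For small $m>0$ put
$$H(a)=1-2m\int_a^{a_2}\frac{\chi(u)}{u^2q(u)}\,du.$$
This function has a single zero $a_0\in(0,a_1)$, and the zero is simple. For $a_0\leq a\leq a_2$ and $\vartheta\in\R/2\pi\mathbb Z$ define
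$$g_Z=\frac{da^2}{Hq^2}+\ell^2H\,d\vartheta^2+a^2k,\qquad\ell=\frac{a_0^2}m.$$
Let $f=\sqrt H$, and let a dot denote the derivative in radial arc length. Then $\dot a=fq$ and $\dot f=m\chi/a^2$. In particular $\ell\dot f=1$ at $a_0$. So the first two terms define a smooth metric on a disc $D^2$, and $a$ is a smooth function on it. The Ricci eigenvalues in the circle, radial and spherical directions are
\begin{align*}
-\frac{\ddot f}f-\frac{2\dot a\dot f}{af}&=-\frac{mq\chi_a}{a^2},\\
-\frac{\ddot f}f-\frac{2\ddot a}a&=-\frac{mq\chi_a}{a^2}-\frac{2Hqq_a}a,\\
\frac{K_k-\dot a^2}{a^2}-\frac{\ddot a}a-\frac{\dot a\dot f}{af}&=\frac1{a^2}\Big[K_k-q^2\Big(H+\frac{2m\chi}{aq}\Big)-aHqq_a\Big].
\end{align*}
Since $q$ decreases, $H\leq1-\frac{2m}{q(a)}(\frac1a-\frac1{a_1})$ for $a\leq a_1$. So $H+2m\chi/(aq)\leq1+Cm$ for all $a$, and the third eigenvalue is positive for small $m$. Fix such an $m$. Then $\Ric(g_Z)\geq0$, and $\Ric(g_Z)>0$ where $\chi_a<0$.

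Near $a_2$ we have $g_Z=\gamma+\ell^2d\vartheta^2$. This formula extends $g_Z$ to a metric with edges on
$$Z=(\Sp^2\times D^2)\cup\big(\{r\geq\tfrac18\}\times\Sp^1\big).$$
It is invariant under $G$, acting on the first factors, and it equals $g_E+\ell^2d\vartheta^2$ for $r\geq R_0$. It is smooth on the connected open set $Z^\circ$ obtained by removing the points with $r\leq9$ whose first coordinate lies in $\mathcal A$.

\medskip
\noindent\textbf{Step 3: The ALE end.}
Let $\Lambda$ be a $W$-invariant set of $N$ points on the sphere $\{|x|=N\ell/2\}$ which contains the six points on the axes. We can take $N$ arbitrarily large. Put
$$V=\sum_{p\in\Lambda}\frac1{2|x-p|},\qquad g_X=\ell\,(Vg_E+V^{-1}\omega^2),$$
where $\omega$ is a connection with curvature $*dV$ on a circle bundle over $\R^3\setminus\Lambda$. Adding one point over each $p\in\Lambda$ gives a smooth complete Ricci-flat manifold $(X,g_X)$, by Gibbons--Hawking \cite{GH}.

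The group $G$ preserves $*dV$, and $\R^3\setminus\Lambda$ is simply connected. So each element of $G$ has a unique connection-preserving lift which is the identity on the fiber over $0$. These lifts give an isometric action of $G$ on $X$.

Consider the lift of the rotation about one axis. It rotates the fibers over that axis by an angle which is locally constant away from $\Lambda$. Hence it fixes the two-sphere lying over the segment between the two points of $\Lambda$. The fixed set of an isometry is a submanifold, so near the poles of this sphere there are no other fixed points. Therefore no point over the two unbounded rays is fixed.

Trivialize the bundle over $\{|x|<N\ell/2\}$ by radial parallel transport. Then $G$ acts there by $(x,\vartheta)\mapsto(\sigma x,\vartheta)$, $\sigma\in G$. We have $V(0)=1/\ell$, and on any fixed ball all derivatives of $V$ tend to zero as $N\to\infty$. Hence $g_X\to g_E+\ell^2d\vartheta^2$ smoothly over fixed balls.

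We replace the part of $X$ over $\{|x|\leq R_0\}$ by the corresponding part of $Z$, and interpolate between the metrics with a radial cutoff function on $D=\{R_0\leq|x|\leq2R_0\}\times\Sp^1$. The result is a manifold $X'$ with a $G$-invariant metric $g_N$. It has $\Ric\geq0$ outside $D$, and $\Ric\geq-o(1)$ on $D$ as $N\to\infty$.

Take a $G$-invariant $\psi$ from Lemma \ref{spread} on $(Z^\circ,g_Z)$, for this $D$ and for an invariant $U$ relatively compact in $\{\Ric(g_Z)>0\}$. Fix $\tau>0$ so small that $e^{-2\tau\psi}g_Z$ has $\Ric>0$ on $\overline U$. For large $N$ we may regard $\psi$ as a function on $X'$, and $g_N\to g_Z$ smoothly on its support. By the stability in Lemma \ref{spread} and by \eqref{concave}, the metric $e^{-2\tau\psi}g_N$ has $\Ric\geq0$ for large $N$, and $\Ric>0$ on $U$. Fix such an $N$.

The points of $X'$ with non-trivial stabilizer form six disjoint two-spheres, one for each half-axis. Each consists of a disc $\{\pm e_i\}\times D^2$, a cylinder, and a point over $\Lambda$. The stabilizer of each sphere is $\mathbb Z_2$. The metric is smooth off these spheres and has an edge along them with $|\beta-1|<\frac15$.

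By Section \ref{angles}, $M=X'/G$ is a smooth manifold, and the quotient metric has an edge along three disjoint spheres with $\frac25<\beta<\frac35$. Lemma \ref{smooth} gives a smooth complete metric $g_0$ on $M$ with $\Ric\geq0$, and $\Ric>0$ somewhere, which agrees with the quotient of $g_X$ outside a compact set.

\medskip
\noindent\textbf{Step 4: The two metrics.}
There are no non-zero $W$-invariant homogeneous harmonic polynomials of degree $1$, $2$ or $3$. Hence $V=N/(2|x|)+O(|x|^{-5})$. Identify the circle bundles over large spheres by radial parallel transport. Integrating the curvature from infinity shows that $\omega=\omega_\infty+O(|x|^{-5})$ in the Euclidean norm, where $\omega_\infty$ is a connection with curvature $*d(N/(2|x|))$.

The Gibbons--Hawking metric of $N/(2|x|)$ is the flat cone $\R^4/\mathbb Z_N$. From now on $r$ denotes its radius, a constant multiple of $|x|^{1/2}$. The group $G$ acts on this cone by orientation-preserving isometries, freely away from the vertex. So the end of $M$ is that of $\R^4/\Gamma$, where $\Gamma\subset SO(4)$ has order $4N$ and acts freely on $\Sp^3$. On the end,
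$$\Ric(g_0)=0,\qquad\partial^j(g_0-g_E)=O(r^{-8-j}).$$

In $\R^4$, the eigenvalues of $P(r^{-5})$ are $r^{-7}(75,5,5,5)$. Let $\psi'$ be a smooth function on $M$ equal to $r^{-5}$ near infinity. Then $Q(\psi')\geq4r^{-7}g_0$ with respect to $g_0$ outside a compact set $D$. Take $\psi$ from Lemma \ref{spread}, for this $D$ and for $U$ relatively compact in $\{\Ric(g_0)>0\}$. By \eqref{concave}, for $\tau'\ll\tau\ll1$ the metric
$$g_1=e^{-2(\tau\psi+\tau'\psi')}g_0$$
has positive Ricci curvature everywhere. Near infinity, $cr^{-7}g_1\leq\Ric(g_1)\leq Cr^{-7}g_1$. So $g_1$ is pinched near infinity, and it is pinched on the rest of $M$ by compactness. This proves the first assertion.

For the second, take a large $R$ and cut off $g_0-g_E$ on $\{R\leq r\leq2R\}$. This changes the Ricci tensor there by $O(R^{-10})$, so it stays positive. The metric is now $e^{-2u}g_E$ for $r\geq2R$, where $u=\tau'r^{-5}$. Choose a smooth convex function $\zeta$ with $0\leq\zeta'\leq1$ which vanishes near $0$ and satisfies $\zeta(u)=u-u_0$ for $u\geq\tau'(3R)^{-5}$, with $u_0$ a constant. Let $g_2$ be $e^{-2\zeta(u)}g_E$ on $\{r\geq2R\}$, and $e^{2u_0}$ times the previous metric elsewhere. Since $Q(\zeta(u))\geq\zeta'(u)Q(u)\geq0$, the metric $g_2$ has $\Ric\geq0$. Its Ricci curvature is positive outside $\{r\geq2R\}$, and it equals $g_E$ near infinity. \qed

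\end{document}
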